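\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ce}{\mathscr C}
\newcommand{\Par}{\mathscr P}
\newcommand{\Col}{\mathscr N}
\newcommand{\Ends}{\mathscr E}

\begin{document}

\title[Anti-de Sitter domain walls]{Domain walls between the anti-de Sitter soliton and the black brane}
\author{Claude}
\date{Autonomous unpublished manuscript}

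\begin{abstract}
In 2005, Aharony, Minwalla, and Wiseman found numerically a static solution of the vacuum Einstein equations with negative cosmological constant that joins the planar black brane to the anti-de Sitter soliton. It is the gravitational description of the interface between the deconfined and confined phases of a gauge theory. We prove that such a domain wall exists in every dimension $n+1\ge4$. In Riemannian terms, it is a complete Einstein metric on $\R^4\times\R^{n-3}$ with flat conformal infinity $\R\times\T^2\times\R^{n-3}$, which converges at its two ends to two different fillings of the torus.

The proof is non-perturbative. We confine a periodic array of walls to a cavity and continue it from a Ricci-flat solution by degree theory. A conserved quantity gives bounds that are uniform in the period and in the size of the cavity, and a Liouville theorem identifies the limiting states.
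\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an integer $n\ge3$, put $m:=n-1$, and let $\Omega:=\R\times(0,1)$ have coordinates $(x,y)$. We consider Riemannian metrics in $n+1$ dimensions of the form
\begin{equation}\label{ansatz}
g=e^{2\varphi}(dx^2+dy^2)+\sum_{i=1}^m f_i^2\,d\theta_i^2
\end{equation}
that solve the Einstein equations
\begin{equation}\label{einstein}
\Ric(g)=-ng.
\end{equation}
Here $\varphi$ and $f_i>0$ are functions on $\Omega$, while $\theta_1,\theta_2\in\R/2\pi\Z$ and $\theta_i\in\R$ for $i\ge3$. At each point of the edge $y=0$, at least one of the two circles must close up smoothly, like the angle in polar coordinates. The set $A_i$ on which $f_i$ vanishes is a union of intervals called \emph{rods}, and a point of $A_1\cap A_2$ is called a \emph{nut}.

The basic example is independent of $x$ and has $A_2=\emptyset$. After a change of variables it reads
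\begin{equation}\label{soliton}
g_1=\frac{db^2}{b^2V}+\Big(\frac{2}{nb_0}\Big)^2b^2V\,d\theta_1^2+b^2\Big(dX^2+\sum_{i\ge2}d\theta_i^2\Big),
\qquad V:=1-\Big(\frac{b_0}b\Big)^n,\quad b\ge b_0 .
\end{equation}
Exchanging $\theta_1$ and $\theta_2$ gives a second solution $g_2$, and for $b_0=2/n$ the two have the same conformal infinity. If $\theta_1$ is regarded as imaginary time, then $g_1$ is the planar black brane and $g_2$ is the anti-de Sitter soliton \cite{HM,Witten}. A \emph{domain wall} is a solution that tends to $g_1$ as $x\to-\infty$ and to $g_2$ as $x\to+\infty$.

Aharony, Minwalla, and Wiseman \cite{AMW} predicted such a wall and computed it numerically. The aim of this paper is to prove that it exists.

\subsection{Statement of results}

Our main theorem is the following.

\begin{theorem}[Domain wall]\label{main}
For every $n\ge3$ there is a smooth complete solution $g$ of \eqref{einstein} on $\R^4\times\R^{n-3}$ of the form \eqref{ansatz}, with
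\[
A_1=\{x\le0,\ y=0\},\qquad A_2=\{x\ge0,\ y=0\},
\]
and with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Conformal infinity)} Near $y=1$ set $\rho:=(f_1\cdots f_m)^{-1/m}$. Then $\rho$ and $\rho^2g$ extend to $y=1$ with $C^2$ bounds that are uniform in $x$, and $\rho f_i=1+O(\rho^n)$. The function $\rho$ is a defining function for $\{y=1\}$, and $\rho^2g$ induces there the complete flat metric $dX^2+\sum_id\theta_i^2$ on $\R\times\T^2\times\R^{n-3}$.
\item \textup{(Limiting states)} The translates $g(\,\cdot+x_0,\cdot\,)$ converge smoothly on compact subsets of $\{0\le y<1\}$ to $g_1$ as $x_0\to-\infty$ and to $g_2$ as $x_0\to+\infty$, where $b_0=2/n$.
\item \textup{(Symmetry)} The map $(x,\theta_1,\theta_2)\mapsto(-x,\theta_2,\theta_1)$ is an isometry, and $f_3=\dots=f_m$.
\end{enumerate}
\end{theorem}

The same argument produces a wall inside a flat boundary of any finite size.

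\begin{theorem}[Walls in a cavity]\label{cavity}
For every $n\ge3$ and $R>0$ there is a smooth solution of \eqref{ansatz}--\eqref{einstein} on $\{0\le y\le1\}$, with the rods and symmetry of Theorem~\ref{main}, such that $f_1=\dots=f_m=R$ on $y=1$. Its boundary is complete and flat. As $x\to-\infty$ and $x\to+\infty$, it converges to the portions $b\le R$ of $g_1$ and $g_2$ respectively, where $(nb_0/2)^2+(b_0/R)^n=1$.
\end{theorem}

\subsubsection*{On the hypotheses}
The two circles at infinity have equal length. This says that the temperature is that of the phase transition, and it is dictated by the balance of pressure across the wall \cite{AMW,MRW}. In particular, Theorem~\ref{main} contains no parameter that could be taken small.

\subsubsection*{On the conclusions}
Replacing $d\theta_1^2$ by $-dt^2$ turns $g$ into a static vacuum spacetime. Its horizon lies over $A_1$. It is connected and nondegenerate, and it is a semi-infinite sheet that closes off smoothly at the nut. The computations in \cite{AMW} also indicate that the wall has positive surface tension. We do not prove this, and we do not address uniqueness or stability.

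\subsection{Earlier work}

In Witten's model of confinement \cite{Witten}, the soliton and the black brane represent the two phases at a first-order transition. The wall of \cite{AMW} shows that they can coexist, and it was the main evidence offered there for large black holes dual to droplets of plasma. Such droplets were later computed by Figueras and Tunyasuvunakool \cite{FT}, who found that their edges approach the wall; see also the survey \cite{MRW}. Emparan and Milanesi \cite{EM} gave an exact four-dimensional droplet, but with an artificial infrared boundary and a curved conformal infinity. Walls in related models have been studied by formal expansion at large dimension \cite{JPW}. To our knowledge, no existence proof for the wall of \cite{AMW} has been given in any dimension.

The mathematical theory of Einstein metrics with prescribed conformal infinity includes perturbations of known solutions \cite{GL}, degree theory in dimension four for compact conformal infinities of nonnegative scalar curvature \cite{An08,ACD}, and four-dimensional constructions from conformally K\"ahler geometry \cite{CL,LL}. Delay \cite{De} has obtained, by bifurcation, fillings with less symmetry than their conformal infinity. None of these results provides a connection between two different fillings along a noncompact boundary.

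The closest work in technique is that of Li--Sun \cite{LS} and Broder--Lafuente \cite{BL}. They use degree arguments to construct torus-invariant Einstein metrics of positive curvature on closed four-manifolds. In the Ricci-flat case, the equations for \eqref{ansatz} reduce to a linear problem, and periodic solutions with alternating rods appear in Khuri--Weinstein--Yamada \cite{KWY}.

\subsection{Idea of the proof}

We introduce three parameters. The Einstein constant becomes $-n\lambda^2$, the conformal infinity is replaced by a boundary on which $f_i=R$, and the single nut is replaced by a periodic array with spacing $L$. This problem is formulated in Section~\ref{formulation}. It is explicitly solvable when $\lambda=0$, and we will pass from there to $\lambda=1$ and then let $R,L\to\infty$.

The normal derivative $P$ of $\log(f_1\cdots f_m)$ is constant along the boundary, and it plays the role of the pressure across the wall. The main danger is that the wall splits in two and opens onto a third $x$-independent solution, the hyperbolic cusp, for which $P=m\lambda$. In Section~\ref{bounds} we show that a quantitative lower bound on $P-m\lambda$ prevents this and every other degeneration, uniformly in $\lambda$, $R$, and $L$.

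In Section~\ref{states} we prove that every limit with a single rod is the explicit solution \eqref{soliton}, up to scaling, or its flat analogue. That solution satisfies the lower bound on $P-m\lambda$ with a factor of two to spare. Hence the bound cannot be lost during the continuation when $L$ is large. Section~\ref{continuation} combines these facts with the Leray--Schauder degree. The results we quote are collected in Appendix~\ref{quoted}.

Several ingredients have precedents. Controlling fronts through a conserved quantity and a classification of the $x$-independent states is the conjugate flow technique of hydrodynamics \cite{Be,CWW}. Splitting the Einstein equations into elliptic equations and constraints of Cauchy--Riemann type is the basis of the numerical schemes in \cite{AMW,Wi}. Identity \eqref{BGH} is from \cite{BGH}, and Lemma~\ref{local} is a variant of the local estimate for static metrics in \cite{An00}. Maximum principles for a curvature component weighted by a power of the orbit volume are also used in \cite{BL}.

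\section{Formulation}\label{formulation}

\subsection{Reduced equations}

Let $g_\Sigma:=e^{2\varphi}(dx^2+dy^2)$. Unless otherwise indicated, $\nabla$, $\Hess$, and the Gauss curvature $K$ refer to $g_\Sigma$, and a subscript $0$ refers to the Euclidean metric. Set
\[
\ell_i:=\log f_i,\qquad W:=f_1\cdots f_m,\qquad s:=\log W,\qquad u_i:=\ell_i-\frac sm,\qquad u:=(u_1,\dots,u_m).
\]
The Laplacian of $g$ acts on functions of $(x,y)$ as $\Delta_M=W^{-1}\dv(W\nabla\,\cdot\,)$. By the warped product formulas, $\Ric(g)=-n\lambda^2g$ is equivalent to
\begin{equation}\label{reduced}
\Delta_M\ell_i=n\lambda^2,\qquad \sum_i\frac{\Hess f_i}{f_i}=(K+n\lambda^2)g_\Sigma .
\end{equation}
The first equations imply $\Delta_Mu=0$ and $\Delta_\Sigma W=nm\lambda^2W$. Given them, the trace of the second is
\begin{equation}\label{gauss}
K=\tfrac n2(m-2)\lambda^2-\sum_{i<j}\nabla\ell_i\cdot\nabla\ell_j .
\end{equation}
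Define the mass function $\mu:=W^{n/m}(|\nabla s|^2-m^2\lambda^2)$. Then \eqref{reduced} and \eqref{gauss} give
\begin{align}
K+\lambda^2&=-\frac{m-1}{2m}\,\mu W^{-n/m}+\frac12|\nabla u|^2,\label{Kmu}\\
\Hess s&=(K+n\lambda^2)g_\Sigma-\frac1m\,ds^2-\sum_idu_i^2,\label{hess s}\\
\nabla\mu&=W^{n/m}\sum_i\Big(|\nabla u_i|^2\nabla s-2(\nabla u_i\cdot\nabla s)\nabla u_i\Big).\label{dmu}
\end{align}

\subsection{Spaces and the periodic problem}\label{spaces}

For $L\ge1$, let $\Sigma:=\overline\Omega$, $\Gamma:=\{y=1\}$, and
\[
A_1:=\bigcup_{j\in\Z}[(2j-1)L,2jL]\times\{0\},\qquad A_2:=\bigcup_{j\in\Z}[2jL,(2j+1)L]\times\{0\}.
\]
Near an interior point of a rod in $A_i$ we use the chart $(x,\xi_i)$ with $\xi_i=y$. Near the nut $(jL,0)$ we use the conformal chart $\xi_1,\xi_2\ge0$ given by $(-1)^j(x-jL)=(\xi_1^2-\xi_2^2)/2$ and $y=\xi_1\xi_2$. Regarding each $(\xi_i,\theta_i)$ as polar coordinates defines a smooth manifold $M$ with orbit space $\Sigma$. We identify subsets of $\Sigma$ with their preimages in $M$.

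Fix $\alpha\in(0,1)$. Let $\Ce^{k+\alpha}$ consist of the functions that are $C^{k+\alpha}$ in these charts after even reflection in each $\xi_i$. As a reference metric we take $g_*:=e^{2\varphi_*}(dx^2+dy^2)$, where
\[
\varphi_*:=-\frac12\sum_{j\in\Z}\log\Big|\tanh\frac{\pi(x-jL+\mathrm iy)}4\Big| .
\]
This function is harmonic and nonnegative, and it vanishes on $\Gamma$. The metric $g_*$ is flat, and it is smooth and even in the charts above, with bounds independent of $L$. We write $\psi:=\varphi-\varphi_*$.

For $i=1,2$, fix a $2L$-periodic function $\ell_i^*$ that is $\Ce^\infty$ away from $A_i$ and differs from $\log\xi_i$ by a $\Ce^\infty$ function near $A_i$. Put $\ell_i^*:=0$ for $i\ge3$. The metric \eqref{ansatz} is smooth on $M$ provided that
\begin{equation}\label{smooth}
\psi,\ \ell_i-\ell_i^*\in\Ce^\infty,\qquad |\nabla f_i|=1\ \text{ on }A_i\quad(i=1,2).
\end{equation}

For an integer $k\ge0$, let $D_k:=y^{-k}\dv_*(y^k\nabla_*\,\cdot\,)$. If each $\xi_i$ is viewed as the radius in $\R^{k+1}$, then $D_k$ is a smooth positive multiple of the Euclidean Laplacian. Thus interior elliptic estimates, the Harnack inequality, and the strong maximum principle all hold for $D_k$ at rods and nuts.

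\begin{definition}
Let $\Par:=([0,1]\times\{1\})\cup(\{1\}\times[1,\infty))$. A \emph{periodic solution} with parameters $(\lambda,R)\in\Par$ and $L\ge1$ is a solution of \eqref{reduced} and \eqref{smooth} such that $f_i=R$ on $\Gamma$ for all $i$, and which is invariant under $x\mapsto L-x$ and under $(x,\theta_1,\theta_2)\mapsto(-x,\theta_2,\theta_1)$.
\end{definition}

Since $\ell_i$ is subharmonic, a periodic solution has $f_i\le R$. On $\Gamma$, both $\nabla u$ and $\nabla s$ are normal, so \eqref{dmu} shows that
\[
P:=|\nabla s|\big|_\Gamma\qquad\text{and}\qquad\mu_\Gamma:=\mu|_\Gamma=R^n(P^2-m^2\lambda^2)
\]
are constants. We call the solution \emph{admissible} if
\begin{equation}\label{admissible}
P-m\lambda\ge\delta_0R^{-n},\qquad\delta_0:=\tfrac12n^{-n}.
\end{equation}

\subsection{Boundary identities and a maximum principle}

Let $\nu$ be the outward unit normal on $\Gamma$. The principal curvatures of $\partial M$ are $\kappa_i=\partial_\nu\ell_i\ge0$ together with the geodesic curvature $\kappa_0$ of $\Gamma$. The mean curvature is $H=\kappa_0+P$. Because $\partial M$ is flat, the Gauss equation reads
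\begin{equation}\label{gauss bdry}
H^2-\sum_{i=0}^m\kappa_i^2=nm\lambda^2 .
\end{equation}
Using $\sum_{i\ge1}\kappa_i^2\ge P^2/m$, we obtain for $P>0$ that
\begin{equation}\label{H}
H\ge n\lambda+\frac{n}{2mP}(P-m\lambda)^2 .
\end{equation}

\begin{lemma}[Maximum principle]\label{Phi}
Let $g$ be a smooth, metrically complete solution of \eqref{reduced}. If it has a boundary $\Gamma$, assume that $f_j\le R$ with equality on $\Gamma$ for all $j$, and that $P>0$. Suppose that
\[
\Phi_i:=|\nabla f_i|^2-\lambda^2f_i^2
\]
attains a positive maximum at a point where $f_i>0$. Then $\Phi_i$ is constant and $f_i$ has a zero.
\end{lemma}

\begin{proof}
Write $f=f_i$. On the slice $\{\theta_i=0\}$ we have the static equations $\Ric=f^{-1}\Hess f-n\lambda^2g$ and $\Delta f=n\lambda^2f$. With all operators taken on the slice, Bochner's formula gives
\begin{equation}\label{BGH}
\Delta\Phi_i-f^{-1}\nabla f\cdot\nabla\Phi_i=2|\Hess f-\lambda^2fg|^2\ge0 .
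\end{equation}

On $\Gamma$, put $H':=H-\kappa_i$. Then $\Phi_i=R^2(\kappa_i^2-\lambda^2)$ and $\partial_\nu\Phi_i=2R^2\kappa_i(m\lambda^2-\kappa_iH')$. From \eqref{gauss bdry} and $H>0$ we get $H'\ge0$ and
\[
2\kappa_iH'+(1-\tfrac1m)H'^2\ge nm\lambda^2 .
\]
If $\kappa_i>\lambda$ and $\kappa_iH'<m\lambda^2$, then $H'<m\lambda$ and this inequality fails. Hence $\partial_\nu\Phi_i\le0$ wherever $\Phi_i>0$ on $\Gamma$.

The strong maximum principle and the Hopf lemma now show that $\Phi_i$ is a positive constant. Thus $|\nabla f|$ is bounded below, and a descending gradient line of $f$ reaches a zero.
\end{proof}

\section{Uniform bounds}\label{bounds}

In this section $g$ is an admissible periodic solution. The letters $C$ and $\delta$ denote positive constants that depend only on $n$ and $\alpha$ and may change from line to line. Let $d$ and $d_i$ be the distances to $\Gamma$ and $A_i$, and set
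\[
t:=\log R-d .
\]

\subsection{The far field}

\begin{lemma}[Gradient bounds]\label{gradient}
We have $|\nabla f_i|^2\le1+f_i^2$ for $i=1,2$, and $|\nabla\ell_i|\le1$ for $i\ge3$. The rods lie in $\{t\le-\log2\}$. Moreover $f_i\le C\max\{1,e^t\}$ everywhere, and
\begin{equation}\label{comparable}
\delta e^t\le f_i\le Ce^t,\qquad|\nabla\ell_i|+|K|+|\Hess s|\le C\qquad\text{on }\{t\ge-\tfrac12\}.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from Lemma~\ref{Phi}, since $\Phi_i=1$ on $A_i$ and $\lambda\le1$. Integrating them from $\Gamma$ gives $f_i\ge e^t$ for $i\ge3$, and
\[
f_i\ge\sinh(\operatorname{arsinh}R-d)\ge\sinh(t+\log2)\qquad(i=1,2).
\]
This locates the rods and proves the lower bounds. The derivative bounds in \eqref{comparable} then follow with the help of \eqref{gauss} and \eqref{hess s}.

The upper bound on $f_i$ is trivial when $R=1$, so let $\lambda=1$. Let $q$ solve $q''+n\coth(r)q'=n$ with $q(0)=q'(0)=0$. Then $q'\ge0$ and $q(r)\ge r-C$. By Laplacian comparison, $\ell_i-q(\operatorname{dist}(p,\cdot\,))$ is subharmonic on $B(p,d(p))$. Therefore $\ell_i(p)\le\log R-q(d(p))\le t(p)+C$.
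\end{proof}

\begin{lemma}[Decay]\label{decay}
We have $\delta\le\mu_\Gamma\le C$, and
\[
|u|+|\nabla u|+|\mu-\mu_\Gamma|\le Ce^{-nt}\qquad\text{on }\{t\ge-\tfrac12\}.
\]
\end{lemma}

\begin{proof}
By \eqref{comparable}, it suffices to estimate $u$ and $\nabla u$ for $\lambda=1$ and $t\ge0$. In that case $H\ge n$, so $\Delta_Mt\ge n$ and $e^{-nt}$ is superharmonic. The harmonic functions $u_i$ vanish on $\Gamma$ and are bounded on $\{t=-\frac12\}$. By the maximum principle,
\[
|u|\le C(e^{-nt}-R^{-n})\le Ce^{-nt}\min\{1,d\}\qquad\text{on }\{t\ge-\tfrac12\}.
\]
Theorem~\ref{CY}, applied on balls of radius $\frac12\min\{1,d\}$, gives the bound on $\nabla u$.

Now \eqref{dmu} yields $|\nabla\mu|\le Ce^{-nt}$. Integrating along a minimizing geodesic to $\Gamma$ bounds $\mu-\mu_\Gamma$. Evaluating at a point where $t=0$ shows that $\mu_\Gamma\le C$. Finally, \eqref{admissible} gives $\mu_\Gamma\ge\delta_0(P+m\lambda)\ge\delta$, because $\lambda=1$ or $R=1$.
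\end{proof}

The next lemma is where admissibility excludes the cusp.

\begin{lemma}[Depth and collar]\label{depth}
\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
\item $t\ge-C$ on $M$.
\item There is a number $s_1$ with $-\log2\le s_1\le\min\{C,\,m\log R-\delta\}$ such that $\Col:=\{s\ge s_1\}$ is a strip bounded by $\Gamma$ and a properly embedded line $\Gamma'$. On $\Col$ we have $t\ge-\frac14$, $\mu\ge\delta$, and $|\nabla s|\ge\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{decay} and \eqref{Kmu}, there is $t_1=t_1(n)>0$ such that
\begin{equation}\label{t1}
\mu\ge\delta\ \text{ on }\{t\ge t_1\},\qquad K\le-1-\delta\ \text{ on }\{t_1\le t\le t_1+1\}.
\end{equation}
By Lemma~\ref{gradient}, there is $s_0=s_0(n)>0$ with $\{s\ge s_0\}\subset\{t\ge t_1\}$. Fix $R_1=R_1(n)$ so that $\log R_1\ge t_1+1$ and $m\log R_1\ge s_0+1$.

(a) Consider a minimizing geodesic from $\Gamma$ to a point where $t=-D\le-1$, parameterized by $t$. Along it, let $\kappa_0,\dots,\kappa_m$ be the principal curvatures of the level sets of $t$ with respect to $\nabla t$, with $\kappa_0$ corresponding to the direction tangent to $\Sigma$. Let $H$ be their sum. These functions are smooth for $t>-D$, and they satisfy the Riccati equations
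\[
\frac{d\kappa_0}{dt}=-\kappa_0^2-K,\qquad\frac{dH}{dt}=n\lambda^2-\sum_{i=0}^m\kappa_i^2\le n\lambda^2-\frac{H^2}n .
\]
If $R\le R_1$, then \eqref{H} and \eqref{admissible} give $H\ge n\lambda+\delta$ on $\Gamma$. Thus $H$ blows up within distance $n/\delta$, which bounds $D$.

If $R>R_1$, then $\lambda=1$ and the Riccati inequality gives $n\le H\le n\coth(t+D)$. Since $\sum\kappa_i^2-n=\sum(\kappa_i-1)^2+2(H-n)$, it follows that
\[
\int_{t_1}^{t_1+1}(\kappa_0-1)^2\,dt\le H(t_1)-n\le Ce^{-2D}.
\]
Let $\eta\ge0$ be a fixed bump function on $(t_1,t_1+1)$. By \eqref{t1} and the equation for $\kappa_0$,
\[
\delta\le\int\eta\,(-K-1)\,dt=\int\big(\eta\,(\kappa_0^2-1)-\eta'\,(\kappa_0-1)\big)\,dt\le Ce^{-D}.
\]
Again $D$ is bounded.

(b) Flow $\Gamma$ along $-\nabla s/|\nabla s|^2$. If $R>R_1$, the flow exists down to the level $s_1:=s_0$, and the stated bounds hold along it by \eqref{t1}. If $R\le R_1$, the same is true down to $s_1:=m\log R-\delta$, because $P,\mu_\Gamma\ge\delta$ and $|\Hess s|+|\nabla\mu|\le C$ on $\{d\le\frac12\}$. In both cases the flow sweeps out a strip. Beyond it, $W<e^{s_1}$ by the maximum principle, so this strip is $\Col$.
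\end{proof}

For later use, note that $t\le C$ and $d\ge\delta$ on $\{s\le s_1\}$, by \eqref{comparable}.

\subsection{Curvature bounds}

\begin{lemma}[Local estimate]\label{local}
On $\{t\le-\frac12\}$ we have $|\Rm|+|\nabla\ell_i|^2\le C(1+d_i^{-2})$ for $i=1,2$.
\end{lemma}

\begin{proof}
By symmetry we may take $i=2$. Away from $A_2$, view $M$ as a warped product over the smooth three-manifold with metric $g_\Sigma+f_1^2d\theta_1^2$. The Ricci tensor of the base is $-n\lambda^2g+\sum_{j\ge2}f_j^{-1}\Hess f_j$, with Hessians taken on the base, and in dimension three it determines the full curvature. Also, $|\nabla\ell_j|^2$ is a component of $\Hess_M\ell_j$. Hence
\[
|\Rm|+\sum_{j\ge2}|\nabla\ell_j|^2\le C\Big(1+\sum_{j\ge2}|\Hess_M\ell_j|\Big).
\]
On the other hand, the Einstein condition and Bochner's formula give
\[
\Delta_M(1+|\Rm|^2)^{1/2}\ge-C(1+|\Rm|^2),\qquad\Delta_M|\nabla\ell_j|^2=2|\Hess_M\ell_j|^2-2n\lambda^2|\nabla\ell_j|^2 .
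\]
For $B=B(n)$ large, $U:=(1+|\Rm|^2)^{1/2}+B\sum_{j\ge2}|\nabla\ell_j|^2$ therefore satisfies $\Delta_MU\ge\delta U^2-C$. Let $r:=\frac14\min\{1,d_2(p)\}$. Evaluating this inequality at a maximum of $(r^2-\operatorname{dist}(p,\cdot\,)^2)^2U$ on $B(p,r)$, and using Laplacian comparison, gives $U(p)\le Cr^{-2}$.
\end{proof}

\begin{lemma}[Noncollapsing]\label{volume}
If $t(p)\le-\frac12$ and $r\le\delta$, then $\operatorname{vol}B(p,r)\ge\delta r^{n+1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{depth}, a minimizing geodesic from $p$ to $\Gamma$ meets $\Gamma'$ at a point $p'$ after length at most $C$, and $d\ge\delta$ on this portion. Near $p'$ we have $|\nabla s|\ge\delta$ and $|\Hess s|\le C$. Since $\Gamma'$ is a line, a short arc of it through $p'$ is embedded, and under the gradient flow of $s$ it sweeps out a region of area at least $\delta$. On this region $\delta\le f_i\le C$. So a ball in $M$ of small fixed radius about $p'$ has volume at least $\delta$. Apply the Bishop--Gromov inequality along a chain of balls following the geodesic back to $p$.
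\end{proof}

\begin{proposition}[Curvature bound]\label{curvature}
$|K|\le C$ on $\Sigma$.
\end{proposition}

\begin{proof}
Since $K$ is a sectional curvature of $g$, it is enough to bound $|\Rm|$ on $\{t\le-\frac12\}$. Suppose that along a sequence of admissible solutions its maximum $Q_j$ over this set, attained at $p_j$, tends to infinity. Lemma~\ref{local} gives $d_1(p_j),d_2(p_j)\le CQ_j^{-1/2}$. As $t\le-\log2$ on the rods, $B(p_j,\frac1{10})\subset\{t\le-\frac12\}$ for large $j$. By Lemma~\ref{volume}, the metrics multiplied by $Q_j$ and based at $p_j$ subconverge smoothly to a complete, non-flat, Ricci-flat manifold of Euclidean volume growth.

The Killing field $\partial_{\theta_i}$ has length $f_i$, and its covariant derivative has norm $\sqrt2|\nabla f_i|$. For $i\ge3$, Lemma~\ref{gradient} shows that these fields, normalized at $p_j$, become parallel. The limit therefore splits as $Z^4\times\R^{n-3}$. For $i=1,2$, the field vanishes at a bounded rescaled distance from $p_j$, where $|\nabla f_i|=1$. These two fields converge to nonzero Killing fields $T_1,T_2$ on $Z$, which generate a $\T^2$-action and satisfy $|\nabla T_i|\le\sqrt2$. The functions $Q_j^{1/2}f_ie^{\mathrm i\theta_i}$ are uniformly Lipschitz in the rescaled metrics. They subconverge to Lipschitz functions $F_i$ with
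\begin{equation}\label{equivariant}
F_i(\theta\cdot p)=e^{\mathrm i\theta_i}F_i(p),\qquad|F_i|=|T_i|\qquad(i=1,2).
\end{equation}

By Theorem~\ref{ALE}, the blow-downs of $Z$ converge smoothly away from the vertex to a cone $\R^4/G$. The action and the rescaled $F_i$ again subconverge. We obtain a $\T^2$-action on $S^3/G$ satisfying \eqref{equivariant}.

Neither generator of this action vanishes identically. Otherwise, far out in $Z$ there would be an orbit of $T_i$ much smaller than the convexity radius. Its center of mass would be a zero of $T_i$ at which $\nabla T_i$ is small. But a nonzero Killing field with $2\pi$-periodic flow has $|\nabla T_i|\ge\sqrt2$ at each zero.

By \eqref{equivariant}, the isotropy group of a point of $S^3/G$ is the product of those coordinate circles whose generators vanish there. So the action is free on a dense open set, and its orbit space is a circle or an interval. In the first case the fundamental group is infinite. In the second, $S^3/G$ is the union of two solid tori, each filling in a coordinate circle, and the fundamental group is $\Z$ or trivial. As $G$ is finite, it must be trivial. Then $Z$ is flat by the rigidity case of Bishop--Gromov, a contradiction.
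\end{proof}

\begin{lemma}[Distance to the rods]\label{near rods}
On $\Gamma'$ we have $d_A:=\min\{d_1,d_2\}\le C$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{gradient} and~\ref{local}, all the $\nabla\ell_i$ are bounded where $d_A\ge1$. Integrating along a minimizing geodesic toward $\Gamma$ and using Lemma~\ref{depth}(a), we find that $|u|\le C$ and $s\ge-C$ wherever $d_A\ge C$.

Let $\omega(r)$ be the supremum of $\max_i|u_i|$ over all admissible solutions and all points with $d_A\ge r$. We claim that its limit $\omega_\infty$ as $r\to\infty$ is zero. Suppose not. By Lemma~\ref{decay} and $u|_\Gamma=0$, there is $\eta>0$ such that $|u|\le\omega_\infty/2$ on $\{d\le\eta\}\cup\{t\ge1/\eta\}$. Choose solutions and points $p_j$ with $d_A(p_j)\ge2j$ and, for some index and sign, $\pm u_i(p_j)\to\omega_\infty$. The function $\omega(j)\mp u_i$ is nonnegative and harmonic on $B(p_j,j)$, and it tends to zero at $p_j$. A minimizing geodesic from $p_j$ toward $\Gamma$ reaches $\{d\le\eta\}\cup\{t\ge1/\eta\}$ after a bounded length. By the Harnack inequality, $\pm u_i\to\omega_\infty$ at the first such point. This contradiction proves the claim.

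Now suppose $d_A(p)=r$ is large for some $p\in\Gamma'$, and follow the descending gradient line of $s$ from $p$ for a length $l$. On it $d\ge\delta$, so Theorem~\ref{CY} and \eqref{dmu} give $|\nabla\mu|\le C\omega(r-l-1)^2$. If $r$ is large in terms of $l$, then $\mu\ge\mu(p)/2$ along the line. Hence $|\nabla s|\ge\delta$ there, and $s$ decreases by at least $\delta l$. For $l=l(n)$ large, this contradicts $s\ge-C$.
\end{proof}

\subsection{The conformal factor}

We now convert these intrinsic bounds into bounds in the coordinates $(x,y)$. Let $\rho$ be a fixed smooth, positive, nonincreasing function of $W$ that equals $W^{-1/m}$ for $W\ge\frac12$ and is constant for $W\le\frac14$. Define
\[
\bar g:=\rho^2g_\Sigma=e^{2\chi}g_*,\qquad\chi:=\psi+\log\rho,\qquad\zeta:=\rho-R^{-1}.
\]
Barred quantities refer to $\bar g$. On $\Col$, equations \eqref{Kmu} and \eqref{hess s} become
\begin{equation}\label{barred}
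\bar K=-\frac n{2m}\,\mu\rho^{n-2}+\frac12|\bar\nabla u|^2,\qquad
\overline{\Hess}\,\rho=\frac\rho m\Big(\sum_idu_i^2-\bar K\bar g\Big).
\end{equation}
Lemmas~\ref{decay} and~\ref{depth} give
\begin{equation}\label{collar}
|u|\le C\rho^n,\qquad|\bar\nabla u|\le C\rho^{n-1},\qquad|\mu|\le C,\qquad\delta\le|\bar\nabla\rho|=\tfrac1m|\nabla s|\le C\qquad\text{on }\Col .
\end{equation}

\begin{proposition}[Conformal factor]\label{conformal}
We have $\|\chi\|_{\Ce^\alpha}\le C$ and $\delta(1-y)\le\zeta\le C(1-y)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the equation for $\chi$.} On $\Col$, \eqref{barred} and \eqref{collar} give $|\bar K|\le C$ and $|\overline{\Hess}\,\rho|\le C\rho^{n-1}$. In particular, the geodesic curvature of $\Gamma$ satisfies $|\bar\kappa|\le CR^{1-n}$. Outside $\Col$, the quantities $K$, $W$, $|\nabla W|$, and $\Delta_\Sigma W$ are bounded. So $\bar K$ and $|\bar\nabla\rho|$ are bounded on all of $\Sigma$. Since $g_*$ is flat,
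\begin{equation}\label{chi}
\bar\Delta\chi=-\bar K\quad\text{in }\Sigma,\qquad\partial_{\bar\nu}\chi=\bar\kappa-e^{-\chi}\partial_y\varphi_*\quad\text{on }\Gamma .
\end{equation}

\emph{Step 2: a barrier.} On $\Gamma'$, $\zeta$ equals a constant $\zeta_1\in[\delta,C]$. For $B=B(n)$ large, $e^{-B\zeta}$ is $\bar g$-subharmonic on $\Col$. As $y$ is harmonic and nonnegative,
\[
y\ge\frac{e^{-B\zeta}-e^{-B\zeta_1}}{1-e^{-B\zeta_1}}\qquad\text{on }\Col .
\]
Outside $\Col$ we have $\zeta\ge\zeta_1$. Hence $1-y\le C\zeta$ everywhere, and $e^{-\chi}=|\bar\nabla y|\le C$ on $\Gamma$. Both right-hand sides in \eqref{chi} are therefore bounded.

\emph{Step 3: a Harnack inequality.} Let $U$ be either $\max\chi-\chi$ or $\chi-\min\chi$. We claim that $1+U(q)\le C(1+U(p))$ whenever $p$ and $q$ are within $\bar g$-distance $\delta$.

Glue four copies of $\Sigma$ by reflection across $A_1$ and $A_2$. This gives a smooth surface of bounded curvature whose boundary consists of copies of $\Gamma$. Away from the boundary, pull $U$ back by the exponential map. Near the boundary, pull it back by the normal exponential map and reflect evenly. The latter map is defined for a uniform time, because the Hessian bound forces $\rho$ to increase along normal geodesics. In either case we obtain a nonnegative weak solution of a uniformly elliptic equation in divergence form on a disc of fixed size. Its right-hand side is a bounded function plus the divergence of a bounded vector field. The claim follows from \cite[Theorems~8.17 and~8.18]{GT}.

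\emph{Step 4: conclusion.} By Lemma~\ref{depth} and \eqref{collar}, every point is within $\bar g$-distance $C$ of both $\Gamma$ and $\Gamma'$. By Lemma~\ref{near rods}, it is also within $\bar g$-distance $C$ of the rods. So a maximum point of $\chi$ lies on a curve of $\bar g$-length at most $C$ that joins $y=0$ to $y=1$. On this curve $\chi\ge\max\chi-C$ by Step~3, and its $g_*$-length is at least $1$. Thus $\max\chi\le C$.

Next, let $p$ be a minimum point, so that $\chi\le\min\chi+C$ on the unit $\bar g$-ball about $p$. The vertical segment through $p$ has $g_*$-length at most $C$. If $\min\chi$ were very negative, the segment would stay in this ball and have very small $\bar g$-length. This is impossible, since $\zeta$ changes by at least $\zeta_1$ along it.

Hence $|\chi|\le C$, and the H\"older bound follows from \eqref{chi}. Integrating $|\bar\nabla\rho|\le C$ along vertical segments gives $\zeta\le C(1-y)$.
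\end{proof}

\subsection{Compactness}

Let $\overline\Par:=\Par\cup\{(1,\infty)\}$. Write $\Sigma_R:=\R\times[0,1]$ for $R<\infty$, and $\Sigma_\infty:=\R\times[0,1)$.

\begin{proposition}[Compactness]\label{compactness}
Consider admissible solutions with $L_j\to\infty$ and $(\lambda_j,R_j)\to(\lambda,R)\in\overline\Par$, each translated by an arbitrary amount in $x$.
\begin{enumerate}[label=\rm(\alph*)]
\item A subsequence converges smoothly on compact subsets of $\Sigma_R$ to a smooth, metrically complete solution of \eqref{reduced} with at most one nut. The limit satisfies the bounds of Proposition~\ref{conformal}, and it satisfies \eqref{collar} for $y\ge1-\delta$. If $f_i$ has no zero in the limit, then $\delta\le\rho f_i\le C$.
\item If $R=\infty$, then $\bar\varphi:=\chi+\varphi_*$, $\rho$, and $u$ are bounded in $C^{2+\alpha}(\R\times[1-\delta,1])$. On $y=1$ they satisfy
\[
\partial_y\bar\varphi=0,\qquad\rho=0,\qquad|\bar\nabla\rho|=1,\qquad u=0,\qquad\nabla_0u=0 .
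\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Proposition~\ref{conformal} shows that $\{y\ge1-\delta\}\subset\Col$. Fix $\eta\in(0,\delta]$ and allow constants to depend on $\eta$. On $\{y\le1-\eta\}$, the function $\rho$ is bounded below. So $\psi$, $f_i$, and $|\nabla_*f_i|$ are bounded there, and $\psi=\chi-\log\rho$ is bounded in $\Ce^\alpha$.

The function $w:=W/y$ solves $D_2w=nm\lambda^2e^{2\psi}w$, and it is bounded above and below on $y=1-\eta$. By the maximum principle and the Harnack inequality, the same holds for $y\le1-\eta$. Near $A_i$ we have $f_i\le C\xi_i$. Since the product of the $f_i$ is $yw$, the upper bounds imply matching lower bounds: $f_i\ge\delta\xi_i$ near $A_i$, and $f_i\ge\delta$ elsewhere.

Now apply Schauder estimates in turn to the equation for $w$, to the first equations in \eqref{reduced}, and to \eqref{gauss}. These gain two derivatives on $w$, $\ell_i-\ell_i^*$, and $\psi$ respectively; their form in the charts is written out in Section~\ref{fixed point}. Iteration gives local bounds on all derivatives.

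If $R<\infty$, the iteration also works up to $\Gamma$, gaining one derivative per cycle, with the Dirichlet conditions $f_i=R_j$ and $\psi=\log(\partial_ys/P)$. The remaining assertions follow by passing to the limit. In particular, $g_\Sigma=\rho^{-2}e^{2\chi}g_*$ is complete.

(b) Along the sequence, $\Delta_0\bar\varphi=-\bar Ke^{2\bar\varphi}$ is bounded near $\Gamma$, and $\partial_y\bar\varphi=\bar\kappa e^{\bar\varphi}\to0$ uniformly on $\Gamma$. The limit is thus a weak solution with zero Neumann data, so it is bounded in $C^{1+\alpha}$. By \eqref{barred}, $\rho$ is bounded in $C^{1,1}$.

We have $\dv_0(\rho^{-m}\nabla_0u)=0$ and $|u|\le C\rho^n$, with $\rho$ comparable to $1-y$. Since $n\ge3$, scaled Schauder estimates on discs of radius $(1-y)/2$ bound $u$ in $C^{2+\alpha}$ up to $y=1$. By \eqref{dmu}, $\mu$ is Lipschitz. Hence $\bar K\in C^\alpha$, which gives $\bar\varphi,\rho\in C^{2+\alpha}$. Finally, $|\bar\nabla\rho|^2=1+\mu\rho^n/m^2$.
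\end{proof}

\section{Classification of the limiting states}\label{states}

For $(\lambda,R)\in\overline\Par$, let $\Ends(\lambda,R)$ be the set of limits in Proposition~\ref{compactness} for which $A_1$ is the entire line $y=0$.

\begin{theorem}[Liouville theorem]\label{liouville}
The set $\Ends(\lambda,R)$ has at most one element, and that element is independent of $x$. For $\lambda=1$ it is the portion $b\le R$ of \eqref{soliton}, where $(nb_0/2)^2+(b_0/R)^n=1$. For $R<\infty$ and any $\lambda$, it satisfies
\[
P-m\lambda\ge2\delta_0R^{-n}.
\]
\end{theorem}

The set $\Ends=\Ends(\lambda,R)$ is translation invariant, and by a diagonal argument it is sequentially compact. We use this as follows. Consider a quantity built continuously from the metric and its derivatives, which in the case $R=\infty$ tends to zero uniformly as $y\to1$. If its supremum over $\Ends\times\Sigma_R$ is positive, then that supremum is attained.

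For $i\ge3$, apply this remark to the harmonic functions $\pm(\ell_i-\ell_2)$, which vanish at $y=1$. The strong maximum principle shows that they vanish identically. We may therefore write
\[
a:=f_1,\qquad b:=f_2=\dots=f_m .
\]
Next apply the remark to $\Phi_2$, which is $O(\rho^{n-2})$ when $R=\infty$ by \eqref{collar}. Since $b$ has no zero, Lemma~\ref{Phi} gives
\begin{equation}\label{Phi2}
\Phi_2\le0 .
\end{equation}

\subsection{A curvature identity}

For the rest of this section, derivatives and norms refer to the metric $\tilde g:=b^{-2}g_\Sigma$, whose Gauss curvature we denote by $k$. Put
\[
v:=\frac ab,\qquad h:=\frac1b,\qquad p:=\nabla\log v,\qquad q:=\nabla\log h,\qquad e:=q-p,\qquad N:=\frac{\Hess v}v .
\]
Thus $g=h^{-2}G$, where $G=\tilde g+v^2d\theta_1^2+\sum_{i\ge2}d\theta_i^2$. The Einstein equations become
\[
\Ric_G+m\frac{\Hess_Gh}h=-\Big(\frac{\Delta_Gh}h+n\frac{\lambda^2-|\nabla h|^2}{h^2}\Big)G .
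\]
The left side annihilates $\partial_{\theta_2}$, so both sides vanish. Taking components and the trace gives
\begin{equation}\label{optical}
m\frac{\Hess h}h=N-k\tilde g,\qquad\tr N=m\,p\cdot q,\qquad k-\tr N=-\frac{nm}2\Phi_2\ge0 .
\end{equation}

For a symmetric tensor $S$, write $\hat S:=(\tr S)\tilde g-S$. Define
\[
\beta:=\frac1{m-1}\in(0,1],\qquad S:=N+\beta k\tilde g,\qquad Y:=\hat Se,\qquad F:=kW^{1-\beta}.
\]

\begin{lemma}\label{identity}
In $\Omega$ we have $\nabla F=W^{1-\beta}Y$ and
\begin{equation}\label{divY}
\dv Y=Y\cdot(\beta e-2p-q)-2\Big(1-\frac1m\Big)\det S+(1-\beta^2)k|e|^2 .
\end{equation}
\end{lemma}

\begin{proof}
On a surface, $\dv\big((\Delta f)\tilde g-\Hess f\big)=-k\nabla f$. Taking $f=v$ and $f=h$ gives
\[
\dv\hat N+\hat Np=-kp,\qquad\dv\hat N-\nabla k+\hat Nq-kq=-mkq .
\]
Subtracting, and using $m\beta=1+\beta$, we find
\[
\nabla k=\hat Ne+k\big((m-1)q-p\big)=Y-(1-\beta)k(p-mq).
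\]
Since $\nabla s=p-mq$, this is the first assertion.

Next, $\dv\hat S=-\hat Np-kp+\beta\nabla k$ and $\hat Ne=Y-\beta ke$. Therefore
\[
(\dv\hat S)\cdot e=Y\cdot(\beta e-p)-(1-\beta)k\,e\cdot\big(p+\beta(p-mq)\big)=Y\cdot(\beta e-p)+(1-\beta^2)k|e|^2 .
\]
From \eqref{optical} we get $\nabla e=-(1-\frac1m)S+p\otimes p-q\otimes q$, and so
\[
\langle\hat S,\nabla e\rangle=-2(1-\tfrac1m)\det S-Y\cdot(p+q).
\]
Adding the last two displays proves \eqref{divY}.
\end{proof}

\begin{lemma}[Sign of the curvature]\label{sign}
Every element of $\Ends$ has $k\ge0$. If $R<\infty$, the geodesic curvature $\tilde\kappa$ of $\Gamma$ is also nonnegative.
\end{lemma}

\begin{proof}
When $R=\infty$, we have $k=e^{2u_2}(\bar K+\bar\Delta u_2)$ and $\bar\Delta u_2=m\rho^{-1}\bar\nabla\rho\cdot\bar\nabla u_2$ near $y=1$. Hence $k=O(\rho^{n-2})$ and $F=O(\rho^\beta)$. So in all cases, if $k<0$ somewhere, there is an element of $\Ends$ for which $F$ attains a negative minimum.

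At a point where $e=0$, \eqref{optical} gives $k\ge\tr N=m|p|^2\ge0$. Thus $e\ne0$ on $\{F<0\}$. The Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
|e|^2\det S=(\tr S)\,Y\cdot e-|Y|^2 .
\end{equation}
Consequently, on $\{F<0\}\cap\Omega$, \eqref{divY} implies
\[
\dv(W^{\beta-1}\nabla F)+\mathbf b\cdot\nabla F\le0
\]
for some locally bounded vector field $\mathbf b$. If the minimum is attained in $\Omega$, then $F$ is constant.

Consider next the rod $y=0$. For $m>2$ we have $F=0$ there. For $m=2$ we have $\beta=1$ and $F=k$, and \eqref{divY} reads $\Delta k+3p\cdot\nabla k+\det S=0$. Near the rod, $p-\nabla\log y$ and $\tr S$ are bounded, and $|e|\ge1$. By \eqref{CH}, the equation has the form $D_3k+\mathbf b\cdot\nabla k=0$ with $\mathbf b$ bounded. So a minimum on the rod again forces $F$ to be constant.

A negative constant is impossible when $R=\infty$. When $R<\infty$, we conclude that the minimum is attained on $\Gamma$. There $v$ and $h$ are constant. With $\tau$ the unit tangent, \eqref{optical} gives
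\[
N(\tau,\tau)=\tilde\kappa\,p\cdot\nu,\qquad k=\tilde\kappa\,(p-mq)\cdot\nu=\tilde\kappa\,\partial_\nu s,
\]
and $\partial_\nu s>0$. Since $e$ is normal and $p+\beta\nabla s=-(1+\beta)e$, at the minimum we obtain
\[
Y\cdot\nu=\big(N(\tau,\tau)+\beta k\big)\,e\cdot\nu=-\frac{(1+\beta)|e|^2}{\partial_\nu s}\,k>0 .
\]
This contradicts $\partial_\nu F\le0$. Hence $k\ge0$, and $\tilde\kappa=k/\partial_\nu s\ge0$.
\end{proof}

\subsection{Proof of the Liouville theorem}

\begin{proof}[Proof of Theorem~\ref{liouville}]
Write $\tilde g=e^{2\tilde\varphi}(dx^2+dy^2)$. As there is no nut, $\varphi_*=0$, and $\tilde\varphi=\chi-\log(\rho b)$ is bounded. By Lemma~\ref{sign} and Proposition~\ref{compactness}(b),
\[
\Delta_0\tilde\varphi=-ke^{2\tilde\varphi}\le0,\qquad\partial_y\tilde\varphi=0\ \text{ on }y=0,\qquad\partial_y\tilde\varphi\ge0\ \text{ on }y=1 .
\]
So $x\mapsto\int_0^1\tilde\varphi\,dy$ is bounded and concave, and hence constant. Both inequalities above must then be equalities. Thus $k\equiv0$, and $\tilde\varphi$ is constant.

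Lemma~\ref{identity} now gives $Y=0$ and $\det N=0$, while \eqref{optical} gives $\tr N\le0$. Therefore $N\le0$, and both $v$ and $h$ are concave functions on the flat strip. Being positive, they are constant on horizontal lines. So $g$ is independent of $x$.

Let primes denote derivatives with respect to $g$-distance from the rod. The Einstein equations reduce to
\[
\frac{b''}b=\frac{a'b'}{ab},\qquad2\frac{b''}b+(n-2)\frac{b'^2}{b^2}=n\lambda^2,
\]
with $a=0$, $a'=1$, $b=b_0$, and $b'=0$ on the rod. If $\lambda=0$, then $R=1$, $b\equiv1$, and $a'\equiv1$. Hence $P=1\ge2\delta_0$. If $\lambda>0$, integration gives
\[
b'=\lambda b\sqrt V,\qquad a=\frac{2b\sqrt V}{n\lambda b_0},\qquad V=1-\Big(\frac{b_0}b\Big)^n .
\]
The condition $a/b=1$ at $y=1$ becomes
\[
(n\lambda b_0/2)^2+\epsilon=1,\qquad\epsilon:=(b_0/R)^n .
\]
This determines $b_0$ uniquely, and it implies $b_0\ge1/n$. The constant $e^{\tilde\varphi}$ is the $\tilde g$-width of the strip, so the metric is also unique in the coordinates $(x,y)$.

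Finally, for $R<\infty$ we compute $P=m\lambda\sqrt{1-\epsilon}+\epsilon/b_0$. Therefore
\[
P-m\lambda=\frac\epsilon{b_0}\Big(1-\frac mn\,\frac{2\sqrt{1-\epsilon}}{1+\sqrt{1-\epsilon}}\Big)\ge\frac{b_0^{n-1}}{nR^n}\ge2\delta_0R^{-n}.\qedhere
\]
\end{proof}

\section{Global continuation}\label{continuation}

\subsection{Reformulation as a fixed point problem}\label{fixed point}

Fix $L\ge1$, and let $\mathscr X$ be the space of functions in $\Ce^\alpha$ that are invariant under $x\mapsto-x$ and $x\mapsto L-x$. Given $(\lambda,R)\in\Par$ and $\psi\in\mathscr X$, we solve three linear problems in succession among $2L$-periodic functions. Each is uniquely solvable by the Lax--Milgram lemma, with weight $y^2$, $W$, and $1$ respectively. Regularity follows from the remarks on $D_k$ in Section~\ref{spaces}.

\begin{enumerate}[label=\rm(\roman*)]
\item Let $w\in\Ce^{2+\alpha}$ solve
\[
D_2w=nm\lambda^2e^{2\psi}w,\qquad w|_\Gamma=R^m,
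\]
and set $W:=yw$ and $s:=\log W$. Then $0<w\le R^m$, so $\partial_ys\ge1$ on $\Gamma$.

\item Let $\ell_i\in\ell_i^*+\Ce^{2+\alpha}$ solve
\[
W^{-1}\dv_*(W\nabla_*\ell_i)=n\lambda^2e^{2\psi}\ \text{ in }\Omega,\qquad\ell_i|_\Gamma=\log R .
\]
The operator is $D_1+\nabla_*\log w\cdot\nabla_*$. Applied to $\log\xi_i$, it gives a smooth multiple of $\partial_{\xi_i}w/(\xi_iw)$, which lies in $\Ce^\alpha$ because $w$ is even. So this is a regular problem for $\ell_i-\ell_i^*$. By uniqueness, $\sum_i\ell_i=s$ and $\ell_3=\dots=\ell_m$, and the $\ell_i$ have the required reflection symmetries. Put $f_i:=e^{\ell_i}$.

\item Let $\psi'\in\Ce^{1+\alpha}$ solve
\[
D_0\psi'=\sum_{i<j}\nabla_*\ell_i\cdot\nabla_*\ell_j-\tfrac n2(m-2)\lambda^2e^{2\psi},\qquad\psi'|_\Gamma=\log\frac{\partial_ys}P .
\]
The right-hand side lies in $\Ce^\alpha$, by evenness and because $\nabla_*\xi_1\cdot\nabla_*\xi_2=0$. Changing the constant $P>0$ shifts $\psi'$ by a constant. We choose $P=P(\lambda,R,\psi)$ so that $e^{-\psi'}|\nabla_*f_1|=1$ at the origin.
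\end{enumerate}

Set $\mathcal T(\lambda,R,\psi):=\psi'$. By Schauder theory, $P$ is continuous and $\mathcal T\colon\Par\times\mathscr X\to\mathscr X$ is continuous and compact.

\begin{lemma}[Recovery of the constraints]\label{constraints}
A fixed point of $\mathcal T(\lambda,R,\cdot\,)$ defines a periodic solution, for which $|\nabla s|=P(\lambda,R,\psi)$ on $\Gamma$.
\end{lemma}

\begin{proof}
Iterating (i)--(iii) shows that $\psi$ and $\ell_i-\ell_i^*$ are $\Ce^\infty$. The value of $|\nabla s|$ on $\Gamma$, the first equations in \eqref{reduced}, and the trace \eqref{gauss} of the second all hold by construction. It remains to show that the trace-free part $\mathcal Q$ of $W\sum_if_i^{-1}\Hess f_i$ vanishes, and that $|\nabla f_i|=1$ on $A_i$.

Over $\Omega$ we have $\Ric(g)+n\lambda^2g=-\mathcal Q/W$. The contracted Bianchi identity says that $\mathcal Q$ is divergence free with respect to $g_\Sigma$. Equivalently, $Q:=\mathcal Q_{xx}-\mathrm i\mathcal Q_{xy}$ is holomorphic.

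Near the interior of a rod in $A_i$, the function $f_i$ is odd in $y$ and the other metric coefficients are even. Hence $\mathcal Q_{xx}=0$ on the rods. On $\Gamma$, the boundary condition in (iii) gives $\mathcal Q_{xy}=W(s_{xy}-\varphi_xs_y)=0$.

In the chart at a nut, parity shows that $\Hess f_1$ and $\Hess f_2$ are $O(|\xi|)$. So the components of $\mathcal Q$ in that chart are $O(|\xi|^2)$. Since $dx^2+dy^2=|\xi|^2|d\xi|^2$, the function $Q$ is bounded.

Thus $\operatorname{Im}Q^2$ is a bounded harmonic function that vanishes on $\partial\Omega$ away from the nuts. It follows that $Q^2$ is a real constant. This constant is nonpositive on the rods and nonnegative on $\Gamma$, so $Q\equiv0$.

On a rod in $A_i$, the equation $\mathcal Q_{xy}=0$ now reads $\partial_x(e^{-\varphi}\partial_yf_i)=0$. So $|\nabla f_i|$ is constant on each rod. By the choice of $P$ and the symmetries, each of these constants is $1$.
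\end{proof}

\subsection{The Ricci-flat solution}

\begin{lemma}\label{start}
At $(\lambda,R)=(0,1)$, the map $\mathcal T$ and the number $P$ are independent of $\psi$. Moreover, $P\to1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
The first statement is clear from (i)--(iii), and so $\mathcal T$ has a unique fixed point. For it, $W=y$ and $\ell_i=0$ for $i\ge3$. Since $\ell_1,\ell_2\le0$ and $\ell_1+\ell_2=\log y$, we have $\log y\le\ell_2\le0$.

For $-L<x<0$, regard $\ell_2$ as an axisymmetric harmonic function on a solid cylinder of radius $1$ in $\R^3$. It vanishes on the lateral boundary and is uniformly bounded in $L^2$ on cross-sections. By separation of variables, it tends to zero with all its derivatives near $x=-L/2$ as $L\to\infty$.

On the segment $x=-L/2$, we have $\varphi=-\ell_2$ at $y=0$. The equation $\mathcal Q_{xx}=0$ gives
\[
\partial_y\varphi=\frac y2\sum_{i=1}^2\frac{\partial_y^2f_i-\partial_x^2f_i}{f_i},\qquad f_1=ye^{-\ell_2},\quad f_2=e^{\ell_2}.
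\]
Hence $\varphi\to0$ uniformly on this segment, and $P=e^{-\varphi}|_\Gamma\to1$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proposition}[Periodic walls]\label{periodic}
For each $R_0\ge1$ there is $L_0(R_0)$ such that an admissible periodic solution with $f_3=\dots=f_m$ exists for all $L\ge L_0(R_0)$ and all $(\lambda,R)\in\Par$ with $R\le R_0$.
\end{proposition}

\begin{proof}
We first claim that, for large $L$, no periodic solution with $R\le R_0$ gives equality in \eqref{admissible}. Otherwise, take such solutions with $L_j\to\infty$ and translate the midpoint of a rod in $A_1$ to the origin. By Proposition~\ref{compactness}, a subsequence converges up to $\Gamma$ to an element of some $\Ends(\lambda,R)$ with $P-m\lambda=\delta_0R^{-n}$. This contradicts Theorem~\ref{liouville}.

Choose $L_0$ so that, for $L\ge L_0$, the claim holds and $P>\delta_0$ in Lemma~\ref{start}. By Proposition~\ref{conformal}, there is $B=B(R_0)$ such that $\|\psi\|_{\mathscr X}<B$ for every admissible solution with $R\le R_0$. Consider
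\[
\mathcal O:=\big\{(\lambda,R,\psi)\in\Par\times\mathscr X:\ R\le R_0,\ \|\psi\|_{\mathscr X}<B,\ P(\lambda,R,\psi)>m\lambda+\delta_0R^{-n}\big\}.
\]
This is a bounded, relatively open set over the compact arc $\Par\cap\{R\le R_0\}$. By Lemma~\ref{constraints}, a fixed point in $\overline{\mathcal O}$ is an admissible solution. By the claim and the choice of $B$, it lies in $\mathcal O$.

Over the endpoint $(0,1)$, the map $\mathcal T$ is constant and its value lies in $\mathcal O$. So the degree of $I-\mathcal T$ there is $1$. Theorem~\ref{LS} gives a fixed point in $\mathcal O$ over every point of the arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\lambda=1$, $R_j=j$, and $L_j\ge\max\{j,L_0(j)\}$. Apply Proposition~\ref{compactness}, without translating, to the solutions given by Proposition~\ref{periodic}. The limit $g$ is a smooth complete solution of \eqref{einstein} with a single nut at the origin. It has the stated rods and inherits the symmetries in (c).

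The map $(x,y)\mapsto(\tanh\frac\pi4(x+\mathrm iy))^{1/2}$ sends $\Sigma_\infty$ onto a quarter disc, compatibly with the charts of Section~\ref{spaces}. So the underlying manifold is the product of an open four-ball with $\R^{n-3}$.

Near $y=1$ we have
\[
\rho^2g=e^{2\bar\varphi}(dx^2+dy^2)+\sum_ie^{2u_i}d\theta_i^2 .
\]
Part (a) follows from Proposition~\ref{compactness}(b) and \eqref{collar}, with $X:=\int_0^xe^{\bar\varphi(x',1)}\,dx'$. This coordinate ranges over all of $\R$ because $\bar\varphi$ is bounded on $y=1$.

Finally, let $x_j\to-\infty$. By Proposition~\ref{compactness} and a diagonal argument, the translates $g(\,\cdot+x_j,\cdot\,)$ subconverge to an element of $\Ends(1,\infty)$. By Theorem~\ref{liouville}, this element is $g_1$ with $b_0=2/n$. As the limit does not depend on the sequence, the whole family of translates converges. The limit at $+\infty$ is $g_2$ by symmetry. This proves (b).
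\end{proof}

\begin{proof}[Proof of Theorem~\ref{cavity}]
For $R\ge1$, repeat the previous argument with $(\lambda,R_j)=(1,R)$ fixed and $L_j\to\infty$. The boundary metric $e^{2\varphi}dx^2+R^2\sum_id\theta_i^2$ is flat, and it is complete by Proposition~\ref{conformal}. For $R<1$, use instead the point $(R,1)\in\Par$, and multiply the resulting metric by $R^2$. The explicit formulas in the proof of Theorem~\ref{liouville} then give the stated limits.
\end{proof}

\appendix
\section{Quoted results}\label{quoted}

We use the standard elliptic theory in \cite{GT}. We also use the Bishop--Gromov inequality, Laplacian comparison, and the smooth compactness of noncollapsed Einstein metrics with bounded curvature; see \cite{Pe}. For the distance $d$ to the boundary of an $(n+1)$-manifold, Laplacian comparison takes the following form \cite{Ka}: if $\Ric\ge-ng$ and the outward mean curvature is at least $n$, then $\Delta d\le-n$ in the sense of distributions.

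\begin{theorem}[Cheng--Yau \cite{CY}]\label{CY}
Let $f$ be harmonic on a relatively compact ball $B(p,r)$, $r\le1$, in the interior of an $(n+1)$-manifold with $\Ric\ge-ng$. Then $|\nabla f(p)|\le C(n)r^{-1}\sup|f|$. If $f\ge0$, then also $|\nabla f(p)|\le C(n)r^{-1}f(p)$.
\end{theorem}

\begin{theorem}[Bando--Kasue--Nakajima \cite{BKN}, Cheeger--Naber \cite{CN}]\label{ALE}
A complete Ricci-flat four-manifold with Euclidean volume growth is asymptotically locally Euclidean. In particular, its blow-downs converge, smoothly away from the vertex, to $\R^4/G$ for a finite group $G\subset O(4)$ acting freely on $S^3$.
\end{theorem}

\begin{theorem}[Leray--Schauder \cite{LeS}]\label{LS}
Let $\mathscr X$ be a Banach space and let $\mathcal O\subset[0,1]\times\mathscr X$ be bounded and relatively open, with slices $\mathcal O_\sigma$. Let $\mathcal T\colon\overline{\mathcal O}\to\mathscr X$ be continuous and compact, with $\mathcal T(\sigma,\psi)\ne\psi$ on $\overline{\mathcal O}\setminus\mathcal O$. Then $\deg(I-\mathcal T(\sigma,\cdot\,),\mathcal O_\sigma,0)$ is independent of $\sigma$. If it is nonzero, every slice contains a fixed point.
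\end{theorem}

\end{document}
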